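\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Euler approximations of Lipschitz SDEs driven by fBm]{The sharp rate of convergence of Euler approximations for Lipschitz equations driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multidimensional non-homogeneous stochastic differential equations driven by fractional Brownian motion with Hurst index $H>1/2$. The coefficients are only Lipschitz in space and may degenerate. We prove that the solution is unique for almost every path of the noise, and that Euler approximations with step $\delta$ converge to it at the rate $\delta^{2H-1}\exp\{C\log^{1-H}(1/\delta)\}$, almost surely and in every $L^q$. The constant $C$ cannot be replaced by any function tending to zero. If the derivative of the diffusion coefficient has modulus of continuity $\log^{-a}(1/r)$, then the rate $\delta^{2H-1}$ is guaranteed if and only if $a>1-H$.
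\end{abstract}

\maketitle

\section{Introduction}

Fractional Brownian motion (fBm) is the basic model of a random perturbation with long memory. Throughout the paper $B=(B^1,\dots,B^m)$ is an fBm with Hurst index $H\in(1/2,1)$: its coordinates are independent centered Gaussian processes with covariance $\frac12(t^{2H}+s^{2H}-|t-s|^{2H})$. For ordinary and for It\^o equations, a Lipschitz condition gives both uniqueness of the solution and the usual rate of the Euler method. For equations driven by fBm, the standard theory \cite{Ly,NR} asks for a diffusion coefficient of class $C^{1+\kappa}$ with $\kappa>1/H-1$.

Under this assumption Mishura and Shevchenko \cite{MS} proved that the error of Euler approximations with step $\delta$ is pathwise $O(\delta^{2H-1-\rho})$ for every $\rho>0$. They required the diffusion coefficient to be H\"older continuous in time of order greater than $H$. For autonomous equations with smoother coefficients, the exact rate $\delta^{2H-1}$ was found by Neuenkirch and Nourdin \cite{NN} in dimension one, and by Hu, Liu and Nualart \cite{HLN} in any dimension and in $L^q$. Davie \cite{D} estimated the error for an arbitrary driving path of finite $p$-variation, and showed that uniqueness can fail when the smoothness of the coefficient is less than $p$. So the regularity of the paths of fBm does not by itself allow one to go below $C^{1/H}$. Matsuda and Mayorcas \cite{MM} went below it by stochastic sewing. They proved uniqueness of adapted solutions for an autonomous \emph{elliptic} diffusion coefficient which is H\"older continuous of order greater than $1/(2H)$, and left open path-by-path uniqueness and the stability estimates needed for numerical schemes. For general degenerate Lipschitz coefficients we know of no earlier result on uniqueness or on convergence of approximations.

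We deal with the equation in $\R^d$
\begin{equation}\label{sde}
X_t=x+\int_0^t b(s,X_s)\,ds+\int_0^t\sigma(s,X_s)\,dB_s,\qquad t\in[0,1];
\end{equation}
any other time horizon reduces to this one by scaling. Put $\br x=(1+|x|^2)^{1/2}$. The coefficients are non-random and satisfy the following conditions.
\begin{itemize}
\item[(A)]
\begin{itemize}
\item[1)] $|b(t,x)-b(t,y)|+|\sigma(t,x)-\sigma(t,y)|\le K|x-y|$;
\item[2)] $|b(t,0)|+|\sigma(t,0)|\le K$.
\end{itemize}
\item[(B)]
\begin{itemize}
\item[1)] $|\sigma(t,x)-\sigma(s,x)|\le K\br x|t-s|^\beta$, where $1-H<\beta\le1$;
\item[2)] $|b(t,x)-b(s,x)|\le K\br x|t-s|^\gamma$, where $0<\gamma\le1$.
\end{itemize}
\end{itemize}
Any additional smoothness is measured by a parameter $a\ge0$. Condition $(\mathrm C_0)$ is empty, and for $a>0$ we put
\begin{itemize}
\item[$(\mathrm C_a)$] $\sigma$ is differentiable in $x$, and for $0<|x-y|\le1$
\[
|\nabla\sigma(t,x)-\nabla\sigma(t,y)|\le K\log^{-a}(e/|x-y|).
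\]
\end{itemize}

The integral with respect to $B$ is the Young integral \cite{Y}. Fix $\alpha\in(1/2,H)$ with $\alpha+\beta>1$, and let $\theta=\alpha\wedge\beta$. We denote by $\|f\|$ the uniform norm, by $[f]_I$ the $\alpha$-H\"older seminorm on an interval $I$, and by $\var_I f$ the $1/\theta$-variation seminorm. The subscript is omitted if $I=[0,1]$. Young's inequality reads
\begin{equation}\label{young}
\Big|\int_s^t f\,dB-f_s(B_t-B_s)\Big|\le C[B]_{[s,t]}(t-s)^\alpha\var_{[s,t]}f .
\end{equation}
It remains true with a slightly smaller $\theta$. Interpolation therefore gives, for some $c>0$,
\begin{equation}\label{interp}
\Big[\int_0^\cdot f\,dB\Big]\le C[B]\,\big(1+\|f\|+\var f\big)\,\|f\|^c .
\end{equation}
A solution is any path in $C^\alpha$ satisfying the equation; it need not be adapted. By Young's inequality, a solution which is H\"older of some order greater than $1-H$ belongs to $C^\alpha$ automatically.

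Let $\delta=1/N$, $t_i=i\delta$ and $\ul t=\delta\lfloor t/\delta\rfloor$. The interpolated Euler approximations are defined by
\[
Y^\delta_t=x+\int_0^t b(\ul s,Y^\delta_{\ul s})\,ds+\int_0^t\sigma(\ul s,Y^\delta_{\ul s})\,dB_s .
\]

The letters $C,c$ stand for positive constants depending only on $H$, $K$, $\alpha$, $\beta$, $\gamma$, $a$, the dimensions, and the exponent $\rho$ where it occurs. The letter $\xi$ stands for a random variable such that $\xi\ge e$ and $\E\xi^q\le C(q)$ for all $q\ge1$. It never depends on the initial point. All three may change from one occurrence to the next, and inequalities containing $\xi$ hold almost surely. A sequence $\xi_1,\xi_2,\dots$ of such variables with common moment bounds can be \emph{merged}: for every $\rho>0$,
\begin{equation}\label{merge}
\xi_k\le k^\rho\xi\quad\text{for all }k,\qquad\text{where }\ \xi=\Big(\sum_k k^{-2}\xi_k^{2/\rho}\Big)^{\rho/2}.
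\end{equation}

The plan of the paper is the following. In Section 2 we estimate integrals $\int F(s,X_s)\,dB_s$, on average over the initial point, using only a uniform bound on $F$. The noise is written as a mixture of Ornstein--Uhlenbeck processes. After normalization by its Jacobian, the flow acts isometrically on $L^2$ and drops out of the estimate, which is why no ellipticity is needed. In Section 3 we deduce path-by-path uniqueness and stability under (A)--(B). Section 4 contains the main result, Theorem \ref{main}. For $\beta,\gamma>2H-1$ it states that
\begin{equation}\label{psi}
\|X-Y^\delta\|\le\xi\br x^C\delta^{2H-1}e^{C\Psi_a(\delta)},\qquad
\Psi_a(\delta)=\begin{cases}\log^{1-H-a}(e/\delta),&a<1-H,\\ \log\log(e/\delta),&a=1-H,\\ 0,&a>1-H.\end{cases}
\end{equation}
By analogy with It\^o equations, one could hope for the rate $\delta^{2H-1}$ for all Lipschitz coefficients. Section 5 shows that this is false. An unbounded extra factor is necessary for every $a\le1-H$, and for $a<1-H$ the order of $\Psi_a$ is the best possible.

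\section{Some properties of integrals along solutions}

We shall also need equations whose coefficients are frozen in time between the grid points, so we slightly enlarge the class of equations. A \emph{clock} is a non-decreasing right-continuous function $\tau\colon[0,1]\to[0,1]$ consisting of finitely many affine pieces. A \emph{system} is a pair $(b,\sigma)$ on $\R^n$ satisfying (A) and (B), with $|t-s|$ replaced by $|\tau(t)-\tau(s)|$ for some clock. Constants never depend on the clock. Two systems driven by the same noise form a system on the product space, with the average of the two clocks and with $CK$ in place of $K$.

An \emph{integrand of order} $L\ge1$ is a function $F\colon[0,1]\times\R^n\to\R^m$ such that, for some clock $\tau$,
\[
|F|\le1,\qquad |F(t,z)-F(s,z')|\le e^L\big(|z-z'|+\br z|\tau(t)-\tau(s)|^\beta\big).
\]
Let $\cD_l$ be the family of dyadic subintervals of $[0,1]$ of length $2^{-l}$. We write $G(I)$ for the increment of a path $G$ over $I$, and put $S_l(G)=\sum_{I\in\cD_l}|G(I)|$. Finally, $\mu$ is the probability measure on $\R^n$ with density proportional to $\br z^{-n-1}$, and
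\[
\dv_\mu v=\dv v-(n+1)\br z^{-2}\,z\cdot v
\]
is the corresponding divergence. For a matrix it is taken column by column. Condition (A) implies $|\dv_\mu b|+|\dv_\mu\sigma|\le C$.

We use three classical facts; see \cite{Ne}, \cite{Le} and \cite[Section 8]{DPV}, respectively.

\begin{proposition}\label{facts}
{\rm(i)} Let $\pi$ be the standard Gaussian measure on $\R$, and let $T_h$ be the transition operator of the stationary Ornstein--Uhlenbeck process with covariance $e^{-\lambda|t-s|}$. Then $\|T_hu\|_{L^q(\pi)}\le\|u\|_{L^2(\pi)}$ for $q=1+e^{2\lambda h}$.

{\rm(ii)} Let $V$ be the a.s.\ finite supremum of a separable centered Gaussian family with variances at most $v$. Then $\E e^{y(V-\E V)}\le e^{vy^2/2}$ for all real $y$.

{\rm(iii)} Let $u$ be continuous on a ball $D\subset\R^n$, and let $p>2n$. Then for $x,y\in D$
\[
|u(x)-u(y)|\le C(n,p)\,|x-y|^{1-2n/p}\Big(\int_D\int_D\frac{|u(x')-u(y')|^p}{|x'-y'|^p}\,dx'dy'\Big)^{1/p}.
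\]
\end{proposition}

The first lemma collects the usual a priori bounds. It is valid for any driving path in $C^\alpha$.

\begin{lemma}\label{apriori}
Every solution $X$ of a system satisfies
\begin{equation}\label{growth}
\|X\|+[X]\le\xi\br{X_s},\qquad s\in[0,1].
\end{equation}
With $v(s,t)=t-s+\tau(t)-\tau(s)$, it also satisfies, for $s<t$,
\begin{equation}\label{step}
\Big|X_t-X_s-\int_s^tb(r,X_s)\,dr-\sigma(s,X_s)(B_t-B_s)\Big|\le\xi\br{X_s}(t-s)^\alpha v(s,t)^\theta .
\end{equation}
Moreover, $\|Y^\delta\|\le\xi\br x$ for all $\delta$. One can take $\xi=\exp\{C(1+[B])^{1/\alpha}\}$.
\end{lemma}

\begin{proof}
Let $I=[s,t]$, $h=t-s$, $M_t=\sup_{r\le t}\br{X_r}$ and $f_r=\sigma(r,X_r)$. Then
\begin{equation}\label{varf}
\var_If\le CM_t(\tau(t)-\tau(s))^\beta+C[X]_Ih^\alpha,
\end{equation}
and \eqref{young} gives $[X]_I\le C(1+[B])(M_t+[X]_Ih^\alpha)$. If $h\le c(1+[B])^{-1/\alpha}$, it follows that $[X]_I\le C(1+[B])M_t$ and $M_t\le2M_s$. Iterating, we get \eqref{growth} for $s=0$. The same argument can be run forward and backward from any $s$.

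For $Y^\delta$ take $f_r=\sigma(\ul r,Y^\delta_{\ul r})$ and define $M_t$ by means of $Y^\delta$. The first jump of $f$ in $I$ is at most $CM_t$, so $\var_If\le CM_t+C[Y^\delta]_Ih^\alpha$. This is all that was used above. Estimate \eqref{step} follows from \eqref{young}, \eqref{growth} and \eqref{varf}. Since $[B]$ has Gaussian tails and $1/\alpha<2$, the stated $\xi$ has all moments.
\end{proof}

Call a system \emph{smooth} if its coefficients and all their space derivatives are bounded and H\"older with respect to the clock, uniformly in space, with the exponents from (B). A smooth system has exactly one solution through each point $(s,x)$, for each driving path in $C^\alpha$. This follows from the deterministic theorem of \cite{NR}, applied on each piece of the clock and in both directions of time. We write $X(z)$ for the solution with $X_0=z$. For an integrand $F$ we put
\[
G_t(z)=\int_0^tF(r,X_r(z))\cdot dB_r .
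\]
By \eqref{interp}, \eqref{growth}, compactness and uniqueness, $X(z)$ and $G(z)$ depend continuously, in the uniform norm, on $z$ and on the driving path in $C^\alpha$.

The next lemma is the core of the argument. It is a version of the principle that $L^2$ bounds for a Feynman--Kac semigroup do not depend on the antisymmetric part of the generator; see \cite[Appendix 1]{KL} and \cite{Wu}.

\begin{lemma}\label{OU}
Let $\eta^1,\dots,\eta^k$ be independent stationary Ornstein--Uhlenbeck processes in $\R^m$ with covariances $e^{-\lambda_i|t-s|}\mathrm{Id}$. Put $\zeta=\sum_ic_i\eta^i$ and $\kappa=\sum_ic_i^2/\lambda_i$. Let $v,\sigma,f$ be bounded non-random functions of $(t,z)$, continuous except at finitely many times, and let $v,\sigma$ have bounded first and second space derivatives. Suppose that $|f(t,z)|\le\bar f(t)$ for a step function $\bar f$. Let $Z(z)$ solve $\dot Z=v(t,Z)+\sigma(t,Z)\zeta_t$, $Z_0=z$, and put
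\[
J(z)=\exp\int_0^1\big(\dv_\mu v(t,Z_t)+\dv_\mu\sigma(t,Z_t)\cdot\zeta_t\big)\,dt .
\]
Then
\begin{equation}\label{FK}
\E\int J(z)^{1/2}\exp\Big\{\int_0^1f(t,Z_t(z))\cdot\zeta_t\,dt\Big\}\mu(dz)\le\exp\Big\{\kappa\int_0^1\bar f(t)^2dt\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $h=1/M$ with an integer $M$. On each interval $[jh,(j+1)h)$ replace $\zeta_t$ by $\zeta_{jh}$, and replace $f(t,Z_t)$ by $f(jh,Z_{jh})$. For fixed $\omega$ and $z$, the modified integrand in \eqref{FK} converges to the original one as $h\to0$. By Fatou's lemma it suffices to estimate the modified expectation, which we call $E_h$.

Let $\pi$ be the standard Gaussian law of $y=(y^1,\dots,y^k)\in\R^{mk}$, and let $\zeta(y)=\sum_ic_iy^i$. Denote by $\varphi_j(\cdot,y)$ the flow of $v+\sigma\zeta(y)$ over the $j$th interval, and by $J_j(\cdot,y)$ the corresponding factor of $J$. By Liouville's formula, $J_j$ is the Jacobian of $\varphi_j$ relative to $\mu$. Hence
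\[
U_ju(z,y)=J_j(z,y)^{1/2}\,u(\varphi_j(z,y),y)
\]
is an isometry of $L^2(\mu\otimes\pi)$. Let $Q_j$ be the multiplication by $\exp\{hf(jh,z)\cdot\zeta(y)\}$. Let $T$ be the transition operator of $(\eta^1,\dots,\eta^k)$ over time $h$, acting in $y$. It is self-adjoint and $T1=1$. The Markov property gives
\[
E_h=\big(1,\ TQ_0U_0\,TQ_1U_1\cdots TQ_{M-1}U_{M-1}1\big)_{L^2(\mu\otimes\pi)} .
\]
All these operators preserve positivity, and by duality $TQ_j$ has the same norm as $Q_jT$. Thus $E_h\le\prod_j\|Q_jT\|_{L^2\to L^2}$.

Consider one scalar coordinate with rate $\lambda$. Apply Proposition \ref{facts}(i) and H\"older's inequality with $1/r+1/q=1/2$, that is, with $r=2\coth(\lambda h)$. For real $w$ we obtain
\[
\|e^{wy}T_hu\|_{L^2}\le\|e^{wy}\|_{L^r}\|u\|_{L^2}=\exp\{w^2\coth(\lambda h)\}\|u\|_{L^2}.
\]
For fixed $z$, the operator $Q_jT$ is a tensor product of operators of this form, so their norms multiply. Therefore
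\[
E_h\le\exp\Big\{\sum_jh\bar f(jh)^2\sum_ic_i^2\,h\coth(\lambda_ih)\Big\}.
\]
As $h\to0$, this tends to the right-hand side of \eqref{FK}.
\end{proof}

\begin{theorem}\label{key}
Consider $M$ pairs, each consisting of a smooth system on $\R^n$ and an integrand. Let $G^*(z)$ be the maximum of $\|G(z)\|$ over these pairs. Then for all $p,q\ge1$
\begin{equation}\label{keyest}
\E\big\|e^{G^*}\big\|_{L^p(\mu)}^q\le M^{q/p}\exp\{Cq\,p^{1/H-1}+Cq^2\}.
\end{equation}
The constant depends neither on the orders of the integrands nor on the bounds in the definition of smoothness.
\end{theorem}

\begin{proof}
We may assume that $q\le p$, since for $q>p$ it suffices to use the estimate with $p=q$.

We approximate fBm by means of Ornstein--Uhlenbeck processes, in the spirit of \cite{CC}. Let $\nu(d\lambda)=H(2H-1)\Gamma(2-2H)^{-1}\lambda^{1-2H}d\lambda$, so that
\[
H(2H-1)|t|^{2H-2}=\int_0^\infty e^{-\lambda|t|}\,\nu(d\lambda).
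\]
For an integer $k$ put $\lambda_i=i/k$ and $c_i^2=\nu((\lambda_{i-1},\lambda_i])$, $1\le i\le k^2$. Form $\zeta$ as in Lemma \ref{OU}. The covariance function of each coordinate of $\zeta$ is positive, is at most $H(2H-1)|t|^{2H-2}$, and tends to this function as $k\to\infty$. By dominated convergence and Kolmogorov's criterion, $\int_0^\cdot\zeta_t\,dt$ converges to $B$ in law in $C^\alpha$. We now use Skorokhod's representation, continuity in the driving path and Fatou's lemma. They reduce the problem to proving \eqref{keyest} with $\zeta_t\,dt$ in place of $dB_t$, uniformly in $k$.

Put $\Lambda=p^{1/H}$ and write $\zeta=\zeta^-+\zeta^+$, where $\zeta^-$ contains the terms with $\lambda_i\le\Lambda$. Let $V=\int_0^1|\zeta_t^-|\,dt$. We have $\E V\le C\nu((0,\Lambda])^{1/2}=C\Lambda^{1-H}$. Also, $V$ is the supremum of $\int_0^1g_t\cdot\zeta^-_t\,dt$ over $|g|\le1$, and the variances of these integrals are at most $1$. Proposition \ref{facts}(ii) yields
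\begin{equation}\label{low}
\E e^{yV}\le\exp\{Cy\,p^{1/H-1}+y^2/2\},\qquad y\ge0 .
\end{equation}
Since $H>1/2$, the parameter $\kappa$ of the process $\zeta^+$ satisfies
\begin{equation}\label{kappa}
\kappa\le\int_0^\infty(\lambda\vee\Lambda)^{-1}\nu(d\lambda)=C\Lambda^{1-2H}=Cp^{1/H-2}.
\end{equation}

Fix one pair, and let $G^+_t=\int_0^tF(r,X_r)\cdot\zeta^+_r\,dr$. Denote by $\E^+$ the conditional expectation given $\zeta^-$. For an interval $I$ and a real $y$, apply Lemma \ref{OU} to $\zeta^+$ with
\[
v=b+\sigma\zeta^-,\qquad f=yF\mathbf 1_I-\tfrac12\dv_\mu\sigma .
\]
The terms containing $\dv_\mu\sigma\cdot\zeta^+$ cancel, and $\int_0^1|\dv_\mu v|\,dt\le C(1+V)$. Hence
\[
\E^+\int e^{yG^+(I)}d\mu\le\exp\{C(1+V+\kappa)+2\kappa y^2|I|\}.
\]
Next, $\|G^+\|\le\sum_{l\ge0}\max_{I\in\cD_l}|G^+(I)|$. Take weights $w_l=c2^{-l/4}$ with sum $1$. H\"older's inequality gives
\begin{align*}
\E^+\int e^{p\|G^+\|}d\mu&\le\prod_{l\ge0}\Big(2^{l+1}\exp\{C(1+V+\kappa)+2\kappa p^2w_l^{-2}2^{-l}\}\Big)^{w_l}\\
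&\le\exp\{C(1+V+\kappa p^2)\}.
\end{align*}
We have $\|G\|\le V+\|G^+\|$. Summing over the pairs and using \eqref{kappa}, we arrive at
\[
\E^+\int e^{pG^*}d\mu\le M\exp\{CpV+Cp^{1/H}\}.
\]
Now \eqref{keyest} follows from the conditional Jensen inequality for the power $q/p\le1$ and from \eqref{low}.
\end{proof}

\section{Uniqueness and stability of solutions of Lipschitz equations}

\begin{theorem}\label{uniq}
Let $0<\rho<1$.

{\rm(i)} For any system, almost surely, exactly one solution passes through each point $(s,x)\in[0,1]\times\R^n$. The solution $X(x)$ with $X_0=x$ is adapted to $B$. For all $x,y$, with $R=\br x+\br y$,
\begin{equation}\label{holder}
\|X(x)-X(y)\|\le\xi R^C\min_s|X_s(x)-X_s(y)|^{1-\rho}.
\end{equation}

{\rm(ii)} If two systems satisfy $|b-b'|+|\sigma-\sigma'|\le C\eps\br x$ with $0<\eps\le1$, then their solutions satisfy $\|X(x)-X'(x)\|\le\xi\br x^C\eps^{1-\rho}$ for all $x$.

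{\rm(iii)} Theorem \ref{key} holds without the assumption of smoothness.
\end{theorem}

\begin{proof}
By \eqref{growth}, it suffices to consider small $\rho$.

\emph{Smooth systems.} As in \cite{CD}, we follow the logarithm of the distance between two solutions. For two smooth systems as in (ii), put
\begin{gather*}
\psi_\eps(x,y)=\tfrac12\log\big(|x-y|^2+\eps^2\br x^2\big),\\
g_\eps(x,y)=\sup_t\big|\psi_\eps(X_t(x),X'_t(y))-\psi_\eps(x,y)\big|.
\end{gather*}
By the chain rule, the coefficient of $dB$ in $d\psi_\eps(X_t,X_t')$ is the function
\[
\frac{(x-y)^{\top}(\sigma(t,x)-\sigma'(t,y))+\eps^2x^{\top}\sigma(t,x)}{|x-y|^2+\eps^2\br x^2}
\]
evaluated at $(X_t,X'_t)$. This function is bounded by a constant $C$ independent of $\eps$, so it is $C$ times an integrand of some order. The coefficient of $dt$ is bounded in the same way. Theorem \ref{key} for the product system, with $p=4n/\rho$, gives
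\begin{equation}\label{two}
\int_{\R^{2n}}e^{pg_\eps}d\mu\le\xi .
\end{equation}
If the systems coincide, every $\eps$ is allowed. Then, by Fatou's lemma, \eqref{two} holds for $\eps=0$ as well.

A ball of radius $r\le1$ centered at $(x,y)$ has measure at least $cr^{2n}R^{-2n-1}$. By \eqref{two}, it contains a point $(x',y')$ with $x'\ne y'$ and
\begin{equation}\label{ball}
e^{g_\eps(x',y')}\le\xi R^Cr^{-\rho/2}.
\end{equation}

From \eqref{two} with $\eps=0$ and Proposition \ref{facts}(iii) we get
\begin{equation}\label{forward}
\|X(x)-X(y)\|\le\xi R^C|x-y|^{1-\rho/2}.
\end{equation}
Conversely, suppose that $r=|X_s(x)-X_s(y)|\in(0,1]$. Choose $(x',y')$ by \eqref{ball}, with $\eps=0$ and radius $r^2$. By \eqref{forward}, $|X_s(x')-X_s(y')|\le\xi R^Cr$. Therefore
\[
|x-y|\le2r^2+e^{g_0(x',y')}|X_s(x')-X_s(y')|\le\xi R^Cr^{1-\rho}.
\]
For $r>1$ the resulting bound is trivial. Together with \eqref{forward}, it proves \eqref{holder} after a change of $\rho$.

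For (ii), use \eqref{ball} with center $(x,x)$ and radius $\eps$. We obtain $\|X(x')-X'(y')\|\le\xi\br x^C\eps^{1-\rho/2}$. It remains to apply \eqref{forward} to each of the two systems.

\emph{General systems.} Multiply the coefficients by a smooth cutoff $\chi(x/k)$, and mollify them in $x$ at scale $1/k$. This gives smooth systems with constant $CK$, which converge to the given system locally uniformly. Let $\xi_k$ be the variable in \eqref{holder} for the $k$th system. By Fatou's lemma, $\xi=\liminf_k\xi_k$ has the required moments. Fix $\omega$ with $\xi<\infty$, and pass to a subsequence along which $\xi_k\to\xi$.

By \eqref{growth}, the solutions of the smooth systems through a given point form a relatively compact family in the uniform norm. By \eqref{interp}, every limit point solves the given system. This proves existence.

For uniqueness we adapt the flow argument of Shaposhnikov \cite{Sh}. Let $X$ be any solution, and fix $s,t$. Take a partition $\{u_i\}$ of $[0,1]$ containing $s$ and $t$. Let $X^{k,u}$ be the solution of the $k$th system through $(u,X_u)$. Applying \eqref{step} to both systems, we get
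\[
\limsup_k\big|X^{k,u_i}_{u_{i+1}}-X^{k,u_{i+1}}_{u_{i+1}}\big|\le C(\omega,X_0)(u_{i+1}-u_i)^\alpha v(u_i,u_{i+1})^\theta .
\]
Since $X^{k,t}_t=X_t$, estimate \eqref{holder} for the smooth systems implies
\[
\limsup_k|X^{k,s}_t-X_t|\le C(\omega,X_0)\sum_i\big((u_{i+1}-u_i)^\alpha v(u_i,u_{i+1})^\theta\big)^{1-\rho}.
\]
For small $\rho$ the number $c=(\alpha+\theta)(1-\rho)-1$ is positive. The $i$th term is at most $(u_{i+1}-u_i)^cv(u_i,u_{i+1})$, and $\sum_iv(u_i,u_{i+1})\le2$. So the sum tends to zero with the mesh, and $X^{k,s}_t\to X_t$. Thus $X$ is determined by $X_s$, and \eqref{holder} passes to the limit.

Uniqueness and compactness now show that the solutions of the smooth systems converge uniformly along the whole sequence. Hence $X(x)$ is adapted, and by \eqref{interp} the integrals $G(z)$ converge too. The smoothing preserves the hypothesis of (ii), up to a constant. So (ii) and (iii) follow by Fatou's lemma.
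\end{proof}

\section{The rate of convergence of Euler approximations}

We first turn the averaged bound of Theorem \ref{key} into a bound valid for all initial points at once.

\begin{lemma}\label{unif}
Consider at most $e^L$ pairs, each consisting of a system and an integrand of order $L$. There is a variable $\xi$, with moment bounds independent of $L$, such that for every pair, every $z$ and every $l\ge0$
\[
[G(z)]\le A,\qquad S_l(G(z))\le A+C2^{l(1-H)},\qquad A=C\big(L^{1-H}+\log(\xi\br z)\big).
\]
\end{lemma}

\begin{proof}
Let $S_l(z)$ be the maximum of $S_l(G(z))$ over the pairs. Multiply each integrand by every function taking a constant value $\pm1$ on each half-open interval of $\cD_l$. The products are again integrands, for other clocks and of other orders. The enlarged family has at most $e^{L+2^l}$ members, and its function $G^*$ dominates $S_l$. Apply Theorem \ref{uniq}(iii), and merge over integers $p\ge1$ and $l\ge0$ by \eqref{merge}. For all such $p$ and $l$,
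\begin{equation}\label{Slp}
\log\big\|e^{S_l}\big\|_{L^p(\mu)}\le\log\xi+Cp^{1/H-1}+C2^{l(1-H)}+(L+2^l)/p .
\end{equation}

Put $Q=L+2^l+\log(\xi\br z)$. By \eqref{interp}, \eqref{growth} and \eqref{holder}, for $|z-z'|\le1$ we have
\[
|S_l(z)-S_l(z')|\le e^{CQ}|z-z'|^c .
\]
Here the variables from \eqref{holder} for the different systems are bounded by $e^L$ times their average. It follows that $S_l\ge S_l(z)-1$ on a ball of measure at least $e^{-CQ}$. So $S_l(z)$ exceeds the right-hand side of \eqref{Slp} by at most $1+CQ/p$. The choice $p=\lceil Q^H\rceil$ gives $S_l(z)\le\log\xi+CQ^{1-H}$, which proves the second estimate.

For the first one, let $I=[s,s+h]$ be a dyadic interval. The path $u\mapsto X_{s+hu}(z)$ solves the system $\big(hb(s+hu,\cdot),h^H\sigma(s+hu,\cdot)\big)$ driven by the fBm $h^{-H}(B_{s+hu}-B_s)$. Apply the second estimate with $l=0$ to the rescaled pairs:
\[
|G(z)(I)|\le Ch^H\big(L^{1-H}+\log(\xi_I\br{X_s(z)})\big).
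\]
By \eqref{merge}, $\xi_I\le\xi/h$ for all dyadic $I$. With \eqref{growth}, this gives $|G(z)(I)|\le Ah^\alpha$. Any interval is, up to its endpoints, a union of non-overlapping dyadic intervals, at most two of each length. The first estimate follows.
\end{proof}

The usual bound for a linear Young equation is exponential in $[G]^{1/\alpha}$. Information on the sums $S_l(G)$ removes the power $1/\alpha$.

\begin{lemma}\label{linear}
Let $A\ge1$, and let a matrix-valued path $G$ satisfy $[G]\le A$ and $S_l(G)\le A+C2^{l(1-\alpha)}$ for all $l\ge0$. If $D,h\in C^\alpha$ and $dD=dG\,D+dh$, then
\[
\|D\|\le e^{CA}\big(\min_t|D_t|+[h]\big).
\]
\end{lemma}

\begin{proof}
If $[h]>0$, append to $D$ a constant coordinate equal to $[h]$, and append to $G$ the column $h/[h]$ and a zero row. Since $S_l(h)\le[h]2^{l(1-\alpha)}$, this reduces the problem to the case $h=0$.

Let $l_0$ be the least integer with $A2^{-l_0\alpha}\le c_0$, where $c_0\le1/4$ is a small constant. For $I\in\cD_{l_0}$, Young's inequality gives $[D]_I\le2A\max_I|D|$, whence $\max_I|D|\le2\min_I|D|$. We may therefore assume that $D$ never vanishes. The increment of $D$ over an interval $J\in\cD_l$, $J\subset I$, is at most $2^{-(l-l_0)\alpha}\min_I|D|$. Comparing the successive dyadic Riemann sums of $\int_IdG\,D$, we get
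\[
|D(I)|\le2\min_I|D|\sum_{l\ge l_0}2^{-(l-l_0)\alpha}\sum_{J\in\cD_l,\ J\subset I}|G(J)|.
\]
The increment of $\log|D|$ over $I$ is at most $|D(I)|/\min_I|D|$ in absolute value. Summing over $I$, we see that the oscillation of $\log|D|$ on $[0,1]$ is at most
\[
C+2\sum_{l\ge l_0}2^{-(l-l_0)\alpha}S_l(G)\le C\big(A+2^{l_0(1-\alpha)}\big)\le CA .
\]
Both inequalities use $\alpha>1/2$.
\end{proof}

The last lemma controls the sum of the one-step errors without a logarithmic loss.

\begin{lemma}\label{quad}
Let $w_i=\delta^\alpha[B]_{[t_i,t_{i+1}]}$. Then $\sum_{i<N}w_i^2\le\xi\delta^{2H-1}$ for all $N$, with a single $\xi$.
\end{lemma}

\begin{proof}
Put $V_N=(\delta^{1-2H}\sum_iw_i^2)^{1/2}$. By self-similarity, $\E V_N^2=\E[B]^2$. The variable $V_N$ is the supremum of the Gaussian variables
\[
\delta^{1/2}\sum_iy_i\cdot g_i,\qquad g_i=\delta^{\alpha-H}\frac{B_{v_i}-B_{u_i}}{(v_i-u_i)^\alpha},
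\]
over $t_i\le u_i<v_i\le t_{i+1}$ and $\sum_i|y_i|^2\le1$. The covariances between the coordinates of $g_i$ and $g_j$ are at most $C(1+|i-j|)^{2H-2}$. Hence the variances of these variables are at most $C\delta N^{2H-1}=CN^{2H-2}$. By Proposition \ref{facts}(ii), $\E|V_N-\E V_N|^q\le C(q)N^{-q(1-H)}$. This is summable for large $q$, so $\sup_NV_N$ has all moments.
\end{proof}

We come to the main result. The function $\Psi_a$ was defined in \eqref{psi}.

\begin{theorem}\label{main}
Assume {\rm(A)}, {\rm(B)} and $(\mathrm C_a)$ for some $a\ge0$, and let $\rho>0$. There are a constant $C$ and a random variable $\xi$ with finite moments of all orders such that, almost surely, for all $x\in\R^d$ and all $\delta=1/N$,
\begin{equation}\label{rate}
\sup_{t\in[0,1]}|X_t-Y_t^\delta|\le\xi\br x^C\Big(\delta^{2H-1}e^{C\Psi_a(\delta)}+\delta^{(\beta\wedge\gamma)-\rho}\Big).
\end{equation}
In particular, let $\beta,\gamma>2H-1$. Then, almost surely and in every $L^q$, the error is

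{\rm(i)} $O\big(\delta^{2H-1}\exp\{C\log^{1-H}(1/\delta)\}\big)$ under {\rm(A)--(B)} alone;

{\rm(ii)} $O(\delta^{2H-1})$ if $a>1-H$, for example if $\nabla\sigma$ is uniformly H\"older in $x$ with any positive exponent.
\end{theorem}

\begin{proof}
\emph{Step 1. Freezing the time.} For a function $f$ of time and space, put $f^N(t,\cdot)=f(\ul t,\cdot)$ and $f^\infty=f$. Let $X^N(x)$ be the solution of the system $(b^N,\sigma^N)$. Theorem \ref{uniq}(ii) and \eqref{merge} give, for all $N$ and $x$,
\begin{equation}\label{freeze}
\|X(x)-X^N(x)\|\le\xi\br x^C\delta^{(\beta\wedge\gamma)-\rho}.
\end{equation}
We may assume that $\rho<\beta\wedge\gamma$. It remains to compare $X^N$ with $Y^\delta$.

\emph{Step 2. Decomposition of $\nabla\sigma$.} For $k\ge0$, let $\sigma_k$ be the mollification of $\sigma$ in $x$ at scale $\exp(-2^k)$. If $a>0$, put $\sigma_{(0)}=\sigma_0$ and $\sigma_{(k)}=\sigma_k-\sigma_{k-1}$. If $a=0$, put $\sigma_{(k)}=\sigma_k$. For $z=(x,y)$ define
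\begin{gather*}
F_k(t,z)=\int_0^1\nabla\sigma_{(k)}(t,y+u(x-y))\,du,\\
G^{N,k}_t(z)=\int_0^tF^N_k(r,X^N_r(x),X^N_r(y))\cdot dB_r .
\end{gather*}
Here $F_k$ is viewed as a $d\times d$ matrix with entries in $\R^m$. By (A), (B) and $(\mathrm C_a)$, the entries of $c2^{ka}F^N_k$ are integrands of order $C2^k$.

From \eqref{interp}, \eqref{growth} and \eqref{freeze} we obtain, with some fixed $\xi_0,C_0,c_0$,
\[
[G^{N,k}(z)-G^{\infty,k}(z)]\le\xi_0\br z^{C_0}\exp(C_02^k)\,N^{-2c_0}.
\]
Until the end of Step 3, assume that
\begin{equation}\label{large}
N^{c_0}\ge\xi_0\br z^{C_0}.
\end{equation}
Then the last seminorm is at most $2^{-ka}$ whenever $N>\exp(C_12^k)$, for a suitable constant $C_1$. The indices $N\le\exp(C_12^k)$, together with $N=\infty$, are covered by one application of Lemma \ref{unif} with $L=C2^k$. Merging over $k$, we conclude that under \eqref{large}, for all $k$ and $l$,
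\begin{equation}\label{Gk}
[G^{N,k}(z)]\le2^{-ka}A_k,\qquad S_l(G^{N,k}(z))\le2^{-ka}\big(A_k+C2^{l(1-\alpha)}\big),
\end{equation}
where $A_k=C\big(2^{k(1-H)}+\log(\xi\br z)\big)$.

\emph{Step 3. Propagation of a perturbation.} Let $D=X^N(x)-X^N(y)$, and put
\[
h_t=\int_0^t\big((\sigma-\sigma_{k_0})^N(r,X^N_r(x))-(\sigma-\sigma_{k_0})^N(r,X^N_r(y))\big)\,dB_r .
\]
We have $|\sigma-\sigma_{k_0}|\le C\exp(-2^{k_0})$. By \eqref{interp}, we can choose $k_0$ so that $2^{k_0}\le C\log(e/\delta)$ and $[h]\le\xi\br z\delta^2$. The difference of the drifts equals $\bar b_rD_r$ for a measurable matrix function with $|\bar b_r|\le K$. Thus $dD=dG\,D+dh$, where
\[
G=\int_0^\cdot\bar b_r\,dr+\sum_kG^{N,k}(z).
\]
The sum is over $0\le k\le k_0$ if $a>0$, and consists of the single term $k=k_0$ if $a=0$. In both cases
\[
\sum_k2^{-ka}\le C,\qquad\sum_k2^{k(1-H-a)}\le C(1+\Psi_a(\delta)).
\]
By \eqref{Gk}, Lemma \ref{linear} applies with $A=C(\Psi_a(\delta)+\log(\xi\br z))$. Hence, under \eqref{large},
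\begin{equation}\label{modulus}
\|X^N(x)-X^N(y)\|\le\xi\br z^Ce^{C\Psi_a(\delta)}\Big(\min_s|X_s^N(x)-X_s^N(y)|+\delta^2\Big).
\end{equation}

\emph{Step 4. Summation of the one-step errors.} Let $Z^i$ be the solution of $(b^N,\sigma^N)$ through $(t_i,Y^\delta_{t_i})$, so that $Z^0=X^N(x)$. By Lemma \ref{apriori}, $\|Z^i\|+[Z^i]\le\xi\br x$. Therefore \eqref{large} holds for all the points $z=(Z^i_0,Z^{i+1}_0)$ as soon as $N\ge\xi_1\br x^{C_2}$, with suitable $\xi_1$ and $C_2$. For smaller $N$ the theorem is immediate, because
\[
\|X-Y^\delta\|\le\xi\br x\le\xi\br xN\delta^{2H-1}\le\xi\xi_1\br x^{1+C_2}\delta^{2H-1}.
\]

On $I=[t_i,t_{i+1}]$ the path $Z^i$ solves the autonomous equation with coefficients $b(t_i,\cdot)$ and $\sigma(t_i,\cdot)$. A first application of \eqref{young} gives $\delta^\alpha[Z^i]_I\le\xi\br x(\delta+w_i)$. A second one gives
\[
d_i:=\max_I|Z^i-Y^\delta|\le C\delta^\alpha[Z^i]_I(\delta+w_i)\le\xi\br x(\delta+w_i)^2 .
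\]
At time $t_{i+1}$ the distance between $Z^i$ and $Z^{i+1}$ is at most $d_i$. By \eqref{modulus} and Lemma \ref{quad},
\begin{align*}
\|X^N-Y^\delta\|&\le\sum_{i<N}\|Z^i-Z^{i+1}\|+\max_id_i\\
&\le\xi\br x^Ce^{C\Psi_a(\delta)}\sum_{i<N}(d_i+\delta^2)\le\xi\br x^Ce^{C\Psi_a(\delta)}\delta^{2H-1}.
\end{align*}
Together with \eqref{freeze}, this proves \eqref{rate}. Statements (i) and (ii) follow by taking $\rho$ small.
\end{proof}

\begin{remark}
Since \eqref{rate} holds for all $x$ simultaneously, the initial value may be random and may depend on the whole path of $B$. For non-random coefficients, the hypotheses of \cite[Theorem 2]{MS} imply those of Theorem \ref{main}(ii). The result of \cite{MS} also allows coefficients depending on $\omega$ and bounds a fractional seminorm of the error. We do not treat these two extensions.
\end{remark}

\begin{remark}
The exponent $\beta\wedge\gamma$ in \eqref{rate} cannot be increased. For $0<\gamma<1$ the function $f(t)=\sum_{j\ge0}2^{-j\gamma}(1-\cos2^{j+1}\pi t)$ is $\gamma$-H\"older, and $\int_0^1(f(t)-f(\ul t))\,dt\ge\delta^\gamma$ when $N$ is a power of $2$. This is the error for $dX=f\,dt$. For $dX=f\,dB$, with $\beta$ in place of $\gamma$, use in addition the inequality $\E(\int_0^1g\,dB)^2\ge H(2H-1)(\int_0^1g\,dt)^2$. It holds because $(|t|^{2H-2}-1)_+$ is positive definite, by P\'olya's criterion.
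\end{remark}

\section{Sharpness of the estimates}

In the example below, one coordinate records the recent increments of the noise. Another coordinate uses this record, and the positive correlation of the increments, to amplify the error of the method.

\begin{theorem}\label{sharp}
Let $0\le a\le1-H$, and let $\vartheta$ be a positive function with $\vartheta(\delta)\to0$ as $\delta\to0$. There are an equation \eqref{sde} with $d=4$, $m=1$, satisfying {\rm(A)}, {\rm(B)} with $\beta=\gamma=1$, and $(\mathrm C_a)$, and a sequence $\delta_n=1/N_n\to0$, such that
\[
\frac{\|X-Y^{\delta_n}\|}{\delta_n^{2H-1}\exp\{\vartheta(\delta_n)\log^{1-H-a}(e/\delta_n)\}}\longrightarrow\infty\quad\text{in probability}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1. The equation.} Fix $r\in(1,1/H)$, and let $\ell_j=cj^{-r}$, $j\ge1$, have sum $1$. Put $s_j=\sum_{i>j}\ell_i$ and $I_j=[s_j,s_{j-1})$. For numbers $L_j$, define
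\[
\Lambda_j=L_j/\ell_j,\qquad\eps_j=e^{-3L_j},\qquad N_j=\big\lceil e^{6L_j/(2H-1)}\big\rceil .
\]
Choose the $L_j$ successively so large that $L_j\ge8/\ell_j$, $L_{j+1}\ge3\Lambda_j$ and $\vartheta(1/N_j)\le\ell_j$. Let $\psi_j$ be the continuous trapezoidal function that vanishes outside $I_j$ and equals $1$ on the middle half of $I_j$. Take $\chi\in C_c^\infty(\R)$ with $|\chi(w)|\le|w|$ everywhere and $\chi(w)=w$ for $|w|\le1$. Put
\begin{gather*}
\phi_j(t)=e^{-2L_j+\Lambda_j(t-s_j)},\qquad\phi=\sum_j\psi_j\phi_j,\\
g(t,u,w)=\sum_j\psi_j(t)L_j^{-a}\,\eps_j\chi(w/\eps_j)\arctan\frac{\Lambda_j^Hu}{\phi_j(t)} .
\end{gather*}
The equation for $X=(X^1,X^2,U,W)$ is
\begin{gather*}
dX^1=-X^2\,dB,\qquad dX^2=X^1\,dB,\qquad dU=\phi(t)\,dB,\\
dW=\big(|(X^1,X^2)|-1\big)\,dt+g(t,U,W)\,dB,\qquad X_0=(1,0,0,0).
\end{gather*}

Let us check the conditions. We have $\ell_j^{-1}\le\Lambda_j\le L_j^2\le e^{L_j}$. On $I_j$ we have $e^{-2L_j}\le\phi_j\le e^{-L_j}$, and so $\Lambda_j^H/\phi_j\le1/\eps_j$. It follows that $\phi$ and $g$ are Lipschitz in all variables. For $t\in I_j$, the space gradient of $g$ changes over a distance $h\le1$ by at most $CL_j^{-a}\min(1,h/\eps_j)$. Considering the cases $h\ge\eps_j^2$ and $h<\eps_j^2$, we see that this is at most $C\log^{-a}(e/h)$. So all the conditions hold. The solution is $(\cos B,\sin B,\int_0^\cdot\phi\,dB,0)$. Note also that $L_{j+1}\ge3\Lambda_j$ implies
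\begin{equation}\label{phi}
0\le\phi(s)\le\phi_j(s),\qquad0\le s\le s_{j-1}.
\end{equation}

\emph{Step 2. Reduction to a Gaussian sum.} Let $N=N_n$, $\delta=1/N$ and $\Delta_l=B_{t_{l+1}}-B_{t_l}$. Denote by $U_l,W_l$ the last two coordinates of $Y^\delta_{t_l}$. For $t_l\in I_j$ put
\[
O_l=\Lambda_j^HU_l/\phi_j(t_l),\qquad f_l=\psi_j(t_l)L_j^{-a}\arctan O_l .
\]
Then $W_0=W_1=0$, $|f_l|\le2$, and
\[
W_{l+1}=W_l+\eps_j\chi(W_l/\eps_j)f_l\Delta_l+\delta D_l,\qquad D_l=\prod_{i<l}(1+\Delta_i^2)^{1/2}-1\ge0 .
\]
By self-similarity and the ergodic theorem, with probability tending to $1$,
\[
\sum_{i<N}\Delta_i^2\le\frac1{16},\qquad\sum_{t_i<s_n}\Delta_i^2\ge\frac12s_n\delta^{2H-1}.
\]
We work on this event. There $|f_l\Delta_l|\le1/2$, so all $W_l$ are non-negative. Also $D_l\ge cs_n\delta^{2H-1}$ for $t_l\ge s_n$.

If some $W_l$ exceeds $\eps_n$, the error is at least $\eps_n\ge\delta^{H-1/2}$, which is more than we claim. Otherwise $W_{l+1}=(1+f_l\Delta_l)W_l+\delta D_l$ for all $t_l\ge s_n$. Let $\mathcal K$ be the set of $k$ for which $t_k$ lies in the first quarter of $I_n$. Use the inequality $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, and then Jensen's inequality for the average over $\mathcal K$:
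\begin{equation}\label{WN}
W_N\ge\delta\sum_{k\in\mathcal K}D_k\prod_{k<l<N}(1+f_l\Delta_l)\ge c\,\ell_ns_n\delta^{2H-1}e^S .
\end{equation}
Here
\[
S=\sum_lc_l\arctan(O_l)\Delta_l,\qquad c_l=\frac{\#\{k\in\mathcal K:k<l\}}{\#\mathcal K}\,\psi_j(t_l)L_j^{-a}\quad(t_l\in I_j).
\]
From now on all indices $k,l$ correspond to grid points in $[s_n,1)$. We have $0\le c_l\le L_j^{-a}\le1$, and $c_l=L_j^{-a}$ on the third quarter of $I_j$.

\emph{Step 3. The size of $S$.} Let $t_l\in I_j$. By \eqref{phi}, $O_l=\int_0^{t_l}o_l(s)\,dB_s$ with a non-random function satisfying
\[
0\le o_l(s)\le\Lambda_j^He^{-\Lambda_j(t_l-s)}.
\]
If $t_l$ is in the third quarter of $I_j$, then also $o_l\ge e^{-2}\Lambda_j^H$ on $[t_l-1/\Lambda_j,t_l)$, because $\delta\le1/\Lambda_j\le\ell_j/8$. Put $\varrho_{lk}=\E O_l\Delta_k\ge0$. Since $\int_{-\infty}^te^{-\Lambda(t-s)}|u-s|^{2H-2}ds\le C\Lambda^{1-2H}$ for every $u$, we obtain
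\[
\E O_l^2\le C,\qquad\varrho_{lk}\le C\delta\Lambda_j^{1-H},\qquad\sum_k\varrho_{lk}\le\E O_lB_1\le C .
\]
On the third quarter of $I_j$ we also have $\varrho_{ll}\ge c\delta\Lambda_j^{1-H}$. Put $y_l=\delta L_j^{-a}\Lambda_j^{1-H}$. Then both $\sum_ly_l$ and $\Sigma=\sum_lc_l\varrho_{ll}$ lie between constant multiples of
\[
\Gamma_n=\sum_{j\le n}\ell_j^HL_j^{1-H-a}\ge cn^{1-rH}.
\]

Let $S'=\sum_lc_l\varrho_{ll}(1+O_l^2)^{-1}$. The difference $S-S'$ is a Skorokhod integral, and Gaussian integration by parts gives
\[
\E(S-S')^2=\sum_{k,l}c_kc_l\,\E\Big[\arctan O_k\,\arctan O_l\ \E(\Delta_k\Delta_l)+\frac{\varrho_{kl}\varrho_{lk}}{(1+O_k^2)(1+O_l^2)}\Big].
\]
The increments of $B$ are positively correlated, so the first terms contribute at most $4\E B_1^2$. In the second terms, by symmetry, it suffices to consider the pairs with $y_k\le y_l$. For them $c_kc_l\varrho_{kl}\varrho_{lk}\le Cy_l\varrho_{lk}$. Summing first over $k$, we get $\E(S-S')^2\le C\Gamma_n$.

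On the other hand, Jensen's inequality gives $S'\ge\Sigma/(1+M)$, where $M=\Sigma^{-1}\sum_lc_l\varrho_{ll}O_l^2$ has expectation at most $C$. Since $\Gamma_n\to\infty$, we conclude that
\begin{equation}\label{Slarge}
P(S\ge x_n)\to1\quad\text{for every non-random sequence }x_n=o(\Gamma_n).
\end{equation}
Finally, $\log\big(n/(\ell_ns_n)\big)=O(\log n)=o(\Gamma_n)$, and
\[
\vartheta(\delta)\log^{1-H-a}(e/\delta)\le C\ell_nL_n^{1-H-a}\le C\ell_n^{1-H}\Gamma_n=o(\Gamma_n).
\]
Take the sum of these two quantities as $x_n$ in \eqref{Slarge}. By \eqref{WN}, the ratio in the theorem tends to infinity in probability.
\end{proof}

\begin{remark}
For $0\le a<1-H$, and in particular for Lipschitz coefficients, Theorem \ref{sharp} shows that $C\Psi_a$ in \eqref{rate} cannot be replaced by any $o(\Psi_a)$. At the borderline $a=1-H$ it shows that the rate $\delta^{2H-1}$ fails. We do not know whether the power of the logarithm given by Theorem \ref{main} is the true size of the loss in this one case.
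\end{remark}

\end{document}
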